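# The Gross–Pitaevskii Limit for Pairs of Fermions in the Attractive Hubbard Model

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider $2N$ spin-½ fermions in the three-dimensional attractive Hubbard model on a torus of side length $L\sim N$. The attraction is large but independent of $N$, so the fermions bind into pairs. Starting from the many-fermion Schrödinger equation, we prove that a condensate of pairs persists and evolves according to the Gross–Pitaevskii equation. The coupling constant is determined by the exact scattering length of two pairs, which comes from a four-fermion problem and is strictly smaller than its Born approximation. In the same limit we compute the ground state energy and prove complete condensation of pairs in the ground state.

## 1 Introduction

The atoms and molecules that condense in the laboratory are bound states of fermions. The claim that they obey the Gross–Pitaevskii (GP) equation is therefore a claim about a fermionic Schrödinger equation. Existing derivations start one step later: they either postulate elementary bosons or replace the many-fermion problem by BCS theory. In this paper we give a derivation from the many-fermion dynamics for the attractive Hubbard model at strong coupling.

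Our starting point is von Keler's treatment of strongly confined Bose gases [Ke]. There a particle in the condensate has the wave function $\Phi\chi$, with $\chi$ frozen by a large spectral gap. Energy conservation suppresses excitations of $\chi$ and controls the gradient of the uncondensed part. A Grönwall estimate for Pickl's counting functional then gives the equation for $\Phi$.

We let the relative coordinate of a pair play the role of the confined direction. Two new problems arise. A fermion has no fixed partner, and the binding energy exceeds the GP energy by a factor $L^2$, so the breaking and exchange of pairs must be controlled very accurately. Moreover, a collision of two pairs is a non-perturbative four-body process.

**Overview.** Section 2 discusses earlier work and Section 3 states the results. Section 4 proves that the pairs are stable, and Section 5 computes the commutator of a pair operator with the Hamiltonian. Section 6 contains the Energy Lemma. The two theorems are proved in Sections 7 and 8.

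## 2 Physical Motivation and Earlier Mathematical Results

### 2.1 Elementary bosons

For bosons in the GP scaling, the ground state energy was computed in [LSY] and condensation was proved in [LS]. The time-dependent equation was derived in [ESY], and with rates in [Pi, BOS, BS]. Three-body forces were treated recently in [TV].

### 2.2 Pairs of fermions

Leggett [Le] and Nozières and Schmitt-Rink [NS] argued that a dilute attractive Fermi gas becomes a Bose gas of pairs. Hainzl and Seiringer [HSe] derived the GP functional from the BCS functional, and Hainzl and Schlein [HSc] derived the GP equation from the Bogoliubov–de Gennes equation. Extensions are given in [BHS, FLS].

These works start from quasi-free states, and their coupling constant is an explicit integral of the two-body bound state. This is not expected to be the true value. For contact forces, BCS theory predicts a pair scattering length of twice the fermionic one, whereas the four-body problem gives about $0.6$ times it [PSS].

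For the Hubbard model, the low-density energy is known in the repulsive case [Gi, SY]. To our knowledge, GP theory for pairs has not been derived from a many-fermion Hamiltonian before, either for the dynamics or for the ground state.

## 3 Mathematical Results

### 3.1 Definition of the model

On the fermionic Fock space over $(\mathbb Z/L\mathbb Z)^3\times\{\uparrow,\downarrow\}$ let
$$H=-\sum_\sigma\sum_{|x-y|=1}c^*_{x\sigma}c_{y\sigma}-U\sum_x n_{x\uparrow}n_{x\downarrow},\qquad n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}.$$
We consider states with equally many $\uparrow$ and $\downarrow$ fermions and call this number $\mathcal N$. The time evolution is $\psi_L(t)=e^{-iL^2Ht}\psi_L$.

Let $A$ be the adjacency operator of $\mathbb Z^3$. For large $U$ there are a unique $m>6$ and a unique $\chi\in\ell^2(\mathbb Z^3)$ with
$$(m-A)\chi=\tfrac U2\delta_0,\qquad \chi(0)=1. \tag{1}$$
The function $\chi$ is positive and decays exponentially, and $\chi(x-y)$ is the two-fermion bound state of energy $-2m$. We set
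$$Z^2=\sum_r\chi(r)^2,\qquad \kappa=\frac1{2Z^2}\sum_r\chi(r)\chi(r+e_1).$$
The constant $\kappa$ is half the inverse effective mass of a pair.

### 3.2 The scattering length of two pairs

Write $\xi=(x_1,x_2,y_1,y_2)\in\mathbb Z^{12}$ for the positions of two $\uparrow$ and two $\downarrow$ fermions. A *four-body function* is antisymmetric in $x_1,x_2$ and in $y_1,y_2$, and is invariant under simultaneous translations. Supports and $\ell^2$-norms of such functions refer to $\mathbb Z^{12}/\mathbb Z^3$. For real $F$ put
$$(F,\theta)=\tfrac14\sum_{\xi\in\mathbb Z^{12}/\mathbb Z^3}F(\xi)\theta(\xi).$$
The four-body Hamiltonian and the state of two free pairs at rest are
$$K_4=4m-A_{x_1}-A_{x_2}-A_{y_1}-A_{y_2}-U\sum_{i,j}\delta_{x_iy_j},\qquad \theta_0=\det[\chi(x_i-y_j)].$$
The function $\mathcal V=K_4\theta_0$ decays exponentially. Indeed, (1) gives for every polynomially bounded four-body function $\theta$
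$$2(\mathcal V,\theta)=-U\sum_{\xi\in\mathbb Z^{12}/\mathbb Z^3}(\delta_{x_1y_2}+\delta_{x_2y_1})\chi(x_1-y_1)\chi(x_2-y_2)\theta(\xi). \tag{2}$$

For a real, finitely supported four-body function $\Omega$, the energy of $\theta_0-\Omega$ is
$$J(\Omega)=(\mathcal V,\theta_0)-2(\mathcal V,\Omega)+(\Omega,K_4\Omega).$$
As for elementary bosons, we define the scattering length $a$ variationally:
$$4\pi\kappa a=Z^{-4}J_*,\qquad J_*=\inf_\Omega J(\Omega),\qquad g=8\pi\kappa a.$$
Lemma 5.1 shows that $a>0$.

The GP energy and equation on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ are
$$E(\varphi)=\int\kappa|\nabla\varphi|^2+\tfrac g2|\varphi|^4,\qquad i\partial_t\varphi=E'(\varphi):=-\kappa\Delta\varphi+g|\varphi|^2\varphi. \tag{3}$$
For $\varphi_0\in H^2$, equation (3) has a unique solution in $C(\mathbb R;H^2)\cap C^1(\mathbb R;L^2)$, which conserves mass and energy [Bo].

### 3.3 The counting functional

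For continuous $\varphi$, the operator
$$b(\varphi)=\frac1{ZL^{3/2}}\sum_y\sum_{r\in\mathbb Z^3}\overline{\varphi\big(\tfrac{y+r/2}{L}\big)}\,\chi(r)\,c_{y\downarrow}c_{y+r,\uparrow}$$
annihilates a pair with centre-of-mass wave function $\varphi$. For a normalized state $\psi$ with $\mathcal N=N$ we define
$$\alpha(\psi,\varphi)=1-\frac{\|b(\varphi)\psi\|^2}{N\|\varphi\|_2^2},\qquad E^\psi=L\langle\psi,(H+2mN)\psi\rangle .$$
Thus $\alpha$ is the fraction of the fermions that do not belong to a condensed pair. We have $\alpha\ge-o(1)$ by (5) below.

### 3.4 Main results

We make the following assumptions.

**A1** The coupling $U\ge U_0$ is fixed, where $U_0$ is the universal constant of Lemma 4.1.

**A2** The number of pairs $N=N_L$ satisfies $N/L\to n\in(0,\infty)$ as $L\to\infty$.

**Theorem 1.** *Assume A1 and A2. Let $\psi_L$ be normalized with $\mathcal N=N$. Let $\varphi_t$ solve (3) with $\varphi_0\in H^2$ and $\|\varphi_0\|_2^2=n$. For each $t$ there is a constant $C(t)$, depending only on $U$, $\varphi_0$ and $t$, such that*
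$$\limsup_{L\to\infty}\alpha(\psi_L(t),\varphi_t)\le C(t)\limsup_{L\to\infty}\Big(|\alpha(\psi_L,\varphi_0)|^{1/2}+|E^{\psi_L}-E(\varphi_0)|\Big).$$

The next theorem shows that the right-hand side vanishes for suitable data, in particular for a gas released from a trap.

**Theorem 2.** *Assume A1 and A2.*

*(a) For every $\varphi\in H^2$ with $\|\varphi\|_2^2=n$ there are normalized $\psi_L$ with $\mathcal N=N$ such that $\alpha(\psi_L,\varphi)\to0$ and $E^{\psi_L}\to E(\varphi)$.*

*(b) Let $V\in C(\mathbb T^3;\mathbb R)$. Let $\psi_L$ be a ground state, with energy $\mathsf E_L$, of $H+L^{-2}\sum_{x,\sigma}V(x/L)n_{x\sigma}$ in the sector $\mathcal N=N$. Then*
$$L(\mathsf E_L+2mN)\to\min_{\|\varphi\|_2^2=n}\Big(E(\varphi)+2\int V|\varphi|^2\Big).$$
*Moreover, $\alpha(\psi_L,\varphi)\to0$ and $E^{\psi_L}\to E(\varphi)$ for the minimizer $\varphi$.*

**Remark 1.**

1. If $\alpha\to0$, the two-particle density matrix has an eigenvalue that is asymptotically as large as Yang's bound allows [Ya]. So Theorem 2(b) proves complete off-diagonal long-range order in the GP limit.
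2. For $V=0$ we obtain $\mathsf E_L=-2mN+4\pi\kappa aN^2/L^3+o(L^{-1})$.
3. The Born approximation is $J(0)$. Since $J(0)\ge J_*>0$ forces $\mathcal V\neq0$, we have $J_*<J(0)$. The Born approximation therefore gives the wrong coupling constant.
4. The size of $U$ matters only in Lemma 4.1. We take no limit $U\to\infty$.

### 3.5 Outline of the proofs

We write $H+2m\mathcal N$ as a sum of squares plus a small exchange term. This bounds all excitations of the pairs by the energy.

We then show that the pair operators, after a small correction, have the commutator with $H$ that (3) predicts. The correction is related to the cubic correlation operators of [BBCS] and to the modified functional of [Pi]. It suffices to treat limits of states, which we describe by Wigner measures as in [AN].

The commutator formula is used three times: for the dynamics, for the lower bound on the energy, and to construct initial data. The final Grönwall argument, with the square-root weight and an Energy Lemma, follows [KP, Ke].

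### 3.6 Outlook

We obtain no rate of convergence. Weakly bound pairs, continuum models and the thermodynamic limit are not covered.

### 3.7 Notation used for the proofs

We put
$$K=H+m\sum_{x,\sigma}n_{x\sigma},\qquad \mathcal H=LK,\qquad d_x=c_{x\downarrow}c_{x\uparrow},\qquad D_x=d_x^*d_x .$$
Sites are read modulo $L$, while displacements run over $\mathbb Z^3$. Displacements that wrap around the torus add terms of norm $O(e^{-cL})$ to our operator identities, and we omit these terms. We write $\langle r\rangle=1+|r|$, denote lattice differences by $\nabla$, and set $[\![\Phi_z]\!]=(\sum_z\|\Phi_z\|^2)^{1/2}$.

Except in Lemma 4.1, we restrict all operators to $\mathcal N\le\bar nL$ for a fixed $\bar n$. In products we tacitly enlarge $\bar n$. Constants in $\lesssim$ may depend on $U$, $\bar n$ and finitely many fixed momenta. Dependence on other parameters is shown by a subscript.

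By Lemma 4.1, $\mathcal H\ge-o(1)$. So for large $L$ we can define
$$\|\psi\|_+^2=\langle\psi,(1+\mathcal H)\psi\rangle,\qquad \|X\|_+=\sup\frac{\|X\psi\|_+}{\|\psi\|_+},\qquad \|X\|_{\rm f}=\sup\frac{|\langle\psi',X\psi\rangle|}{\|\psi'\|_+\|\psi\|_+}.$$
The three-lines theorem gives
$$\|X\|_+^2\lesssim\|X\|\,(\|X\|+\|[X,\mathcal H]\|). \tag{4}$$
The singular value decomposition of $O$ gives
$$\Big\|\sum_{x,y}O(x,y)c_{y\downarrow}c_{x\uparrow}\psi\Big\|\le\|O\|_{\rm HS}\|\mathcal N^{1/2}\psi\|. \tag{5}$$
We also use the commutator
$$[c_{y\downarrow}c_{x\uparrow},K]=(2m-A_x-A_y-U\delta_{xy})c_{y\downarrow}c_{x\uparrow}-U(n_{x\downarrow}+n_{y\uparrow})c_{y\downarrow}c_{x\uparrow}. \tag{6}$$

For $k\in\mathbb Z^3$ and $p=2\pi k/L$ let
$$\hat u_k=L^{-1/2}b(e^{2\pi ik\cdot}),\qquad \hat v_k=L^{-2}\sum_ze^{-ip\cdot z}d_z .$$
The symbol $\hat u_k^\#$ stands for $\hat u_k$ or $\hat u_k^*$. A function $u$ on $\mathbb T^3$ has Fourier coefficients $u_k$, and $u_{\le M}$ is its part with $|k|\le M$. A *polynomial* $P(u)$ is a polynomial in finitely many $u_k,\bar u_k$. The operator $\hat P$ is obtained from it by substituting $\hat u_k,\hat u_k^*$ in normal order.

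## 4 Stability of the Pairs

Let $\bar\sigma$ be the spin opposite to $\sigma$. The operator $\gamma_{x\sigma}=n_{x\bar\sigma}c_{x\sigma}$ removes a fermion from a doubly occupied site, and $\ell_{x\sigma}=(1-n_{x\bar\sigma})c_{x\sigma}$ removes a lone fermion. Define
$$Q_{x\sigma}=c_{x\sigma}-\sum_r\chi(r)\gamma_{x+r,\sigma}=\ell_{x\sigma}-\sum_{r\ne0}\chi(r)\gamma_{x+r,\sigma}. \tag{7}$$
This operator annihilates a single pair at rest. It arises from regarding one spin species as static, as in the Falicov–Kimball model [KL]. For a given $\psi$ put
$$q^2=\sum_{x,\sigma}\|Q_{x\sigma}\psi\|^2,\qquad \Gamma^2=\sum_{x,i}\|\nabla_id_x\psi\|^2,$$
$$B(r)^2=\sum_x\|d_xd_{x+r}\psi\|^2,\qquad S(r)^2=\sum_{x,\sigma}\|\ell_{x\sigma}d_{x+r}\psi\|^2 .$$

**Lemma 4.1.** *There is a constant $U_0$ such that for $U\ge U_0$ and all $\psi$*
$$q^2+\Gamma^2\le C_U\langle\psi,K\psi\rangle+O(e^{-cL})\|\psi\|^2 .$$

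**Lemma 4.2.** *Let $\|\psi\|_+\le1$. Then $[\![c_{z\sigma}\psi]\!]\lesssim L^{1/2}$, and the following hold.*

*(a) $[\![X_z\psi]\!]\lesssim\langle r\rangle L^{-1/2}$ if $X_z$ is any of*
$$Q_{z\sigma},\qquad d_{z+r}-d_z,\qquad c_{z\sigma}c_{z+r,\sigma},\qquad c_{z\downarrow}c_{z+r,\uparrow}-\chi(r)d_z,\qquad [d_z,K].$$
*The same bound holds for every product of at least three annihilation operators within distance $|r|$ of $z$.*

*(b) $\sum_{|r|\le R}B(r)^2\lesssim R^2$ for $1\le R\le L$.*

**Lemma 4.3.** *Let $\|\psi\|_+\le1$.*

*(a) $\|\hat u_k\|^2\le\bar n+o(1)$, $[\hat u_j,\hat u_k]=0$, and $\|[\hat u_j,\hat u_k^*]-\delta_{jk}L^{-1}\|\lesssim L^{-2}$.*

*(b) $\|(\hat u_k-Z\hat v_k)\psi\|\lesssim L^{-1}$, and $\sum_{|k|_\infty\le L/2}|k|^2\|\hat v_k\psi\|^2\lesssim1$.*

*(c) For continuous $V$ we have $\sum_xV(x/L)\|c_{x\sigma}\psi\|^2=Z^2\sum_zV(z/L)\|d_z\psi\|^2+o(L)$.*

### Proofs of the Lemmas

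*Proof of Lemma 4.1.* In this proof $C$ does not depend on $U$, and $m\ge12$. The series $\chi=\frac U2\sum_{j\ge0}m^{-j-1}A^j\delta_0$ gives
$$m-6\le\tfrac U2\le m,\qquad \chi(e_i)\ge\frac1{2m},\qquad \sum_{r\ne0}|r|^2\chi(r)\le\frac Cm .$$
Expand the squares below, using (1) and $c_{z\sigma}^*\gamma_{z\sigma}=\gamma_{z\sigma}^*\gamma_{z\sigma}=D_z$. This yields the identity
$$K=\sum_{\sigma,x,x'}Q_{x\sigma}^*(m-A)_{xx'}Q_{x'\sigma}-\frac U2\sum_\sigma\sum_{z\ne z'}\chi(z-z')\gamma_{z\sigma}^*\gamma_{z'\sigma}. \tag{8}$$
After $\gamma_{z\sigma}$ has acted, the site $z$ carries a lone fermion of spin $\bar\sigma$. Hence, for $z\ne z'$,
$$|\langle\gamma_{z\sigma}\psi,\gamma_{z'\sigma}\psi\rangle|\le\|\ell_{z'\bar\sigma}d_z\psi\|\,\|\ell_{z\bar\sigma}d_{z'}\psi\|. \tag{9}$$
It remains to bound $S$ and $\Gamma$ by $q$.

We have $d_x^2=0$ and $\|d_x\|\le1$. Writing $d_{x+r}-d_x$ as a sum of differences along a path therefore gives $B(r)\le|r|_1\Gamma$.

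Next, apply $d_{x+r}$ to (7). We have $d_z\gamma_{z\sigma}=0$, and $\|\gamma_{z\sigma}\Phi\|=\|d_z\Phi\|$ for every $\Phi$. So for $r\neq0$
$$S(r)\le q+\sqrt2\sum_{s\ne0}\chi(s)B(r-s)\le q+\frac Cm|r|\,\Gamma. \tag{10}$$

Finally, let $y=x+e_i$. From $\ell_{y\downarrow}\gamma_{y\uparrow}=d_y$ and $\ell_{x\uparrow}\gamma_{x\downarrow}=-d_x$ we obtain
$$\ell_{y\downarrow}Q_{x\uparrow}+\ell_{x\uparrow}Q_{y\downarrow}=\chi(e_i)(d_x-d_y)-\sum_{z\ne x,y}\big(\chi(x-z)\ell_{y\downarrow}\gamma_{z\uparrow}+\chi(y-z)\ell_{x\uparrow}\gamma_{z\downarrow}\big).$$
Together with (10), this gives
$$\frac\Gamma{2m}\le Cq+\frac Cm\Big(q+\frac\Gamma m\Big).$$
For large $m$ we conclude that $\Gamma\le Cmq$, and then $S(r)\le C|r|q$ by (10).

By (9), the last term of (8) now has expectation at most $Cq^2$ in absolute value. Hence $\langle\psi,K\psi\rangle\ge(m-6-C)q^2$, and the lemma follows. ∎

*Proof of Lemma 4.2.* The first bound follows from $\mathcal N\le\bar nL$.

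(a) Lemma 4.1 and its proof give $q,\Gamma\lesssim L^{-1/2}$ and $B(r),S(r)\lesssim\langle r\rangle L^{-1/2}$. This settles the first two families. Since $c=\ell+\gamma$, it also settles $c_{z+r,\sigma}d_z$.

In the third and fourth families, insert (7) for the right-hand factor. The resulting terms end in $Q$ or are bounded by terms of the form $c\,d$. The only exception is $\chi(r)c_{z\downarrow}\gamma_{z\uparrow}=\chi(r)d_z$, which has been subtracted.

By (6),
$$[d_z,K]=(2m-U)d_z-\sum_{|e|=1}(c_{z\downarrow}c_{z+e,\uparrow}+c_{z+e,\downarrow}c_{z\uparrow}).$$
Since $2m-U=12\chi(e_1)$, this is a combination of the second and fourth families. Among any three annihilation operators, two have the same spin. This gives the last claim.

(b) On the torus we have $\sum_rB(r)^2\lesssim L^2$ and
$$\sum_r|\nabla B(r)|^2\le\sum_{z,x,i}\|d_z\nabla_id_x\psi\|^2\le\bar nL\Gamma^2\lesssim1 .$$
The discrete Sobolev inequality gives $\|B\|_6^2\lesssim\|\nabla B\|_2^2+L^{-2}\|B\|_2^2\lesssim1$. The claim follows from Hölder's inequality. ∎

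*Proof of Lemma 4.3.* (a) The first bound is (5). The commutator $[\hat u_j,\hat u_k^*]$ is the sum of its vacuum value $\delta_{jk}/L$ and a second-quantized one-body operator. The one-particle norm of the latter is $O(L^{-4})$.

(b) Let $f$ decay exponentially. Lemma 4.2(a) and the Cauchy–Schwarz inequality in $y$ give
$$\Big\|\Big(L^{-2}\sum_{y,r}e^{-ip\cdot(y+r/2)}f(r)c_{y\downarrow}c_{y+r,\uparrow}-\Big(\sum_rf(r)\chi(r)\Big)\hat v_k\Big)\psi\Big\|\lesssim_f L^{-1}. \tag{11}$$
The first claim is the case $f=\chi/Z$. The second follows from Parseval's identity and $L\Gamma^2\lesssim1$.

(c) Insert $c_{x\sigma}=Q_{x\sigma}+\sum_z\chi(x-z)\gamma_{z\sigma}$. Terms containing $Q$ contribute $O(1)$. Terms $\gamma_z^*\gamma_{z'}$ with $z\ne z'$ contribute $O(L^{-1})$ by (9). The diagonal terms give the claim, because $V$ is uniformly continuous. ∎

## 5 The Commutator with a Pair Operator

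If $\nabla\vartheta\in\ell^2(\mathbb Z^3)$, there is a unique constant $\vartheta_\infty$ such that $\vartheta-\vartheta_\infty$ is a limit of finitely supported functions in the norm $\|\nabla\cdot\|_2$. The Sobolev inequality gives
$$\|\vartheta-\vartheta_\infty\|_\infty\le\|\vartheta-\vartheta_\infty\|_6\lesssim\|\nabla\vartheta\|_2. \tag{12}$$

**Lemma 5.1.** *We have $J_*>0$. For each $\varepsilon>0$ there is a real, finitely supported four-body function $\Omega$ with the following property. If $\theta=\vartheta(y_1-y_2)\theta_0+\zeta$ is a four-body function with $\vartheta$ even and $\vartheta(0)=0$, then*
$$|(\mathcal V-K_4\Omega,\theta)-J_*\vartheta_\infty|\le\varepsilon(\|\nabla\vartheta\|_2+\|\zeta\|_2).$$

Let $C_\xi=c_{y_1\downarrow}c_{x_1\uparrow}c_{y_2\downarrow}c_{x_2\uparrow}$, and write $z+\xi$ for the translate of $\xi$ by $z$. With $\Omega$ from Lemma 5.1, the corrected pair operator is
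$$\tilde u_k=\hat u_k+T_k,\qquad T_k=-\frac1{2ZL^2}\sum_ze^{-ip\cdot z}\sum_{\xi:\,y_1=0}\Omega(\xi)\,d_z^*C_{z+\xi}.$$
It lowers $\mathcal N$ by one. By (1) and (6),
$$L[\tilde u_k,\mathcal H]=\mathrm I+\mathrm{II}+\mathrm{III},$$
where
$$\begin{aligned}
\mathrm I&=Z^{-1}\sum_{y,r}e^{-ip\cdot(y+r/2)}\sum_i2\big(1-\cos\tfrac{p_i}2\big)\big(\chi(r+e_i)+\chi(r-e_i)\big)c_{y\downarrow}c_{y+r,\uparrow},\\
\mathrm{II}&=-UZ^{-1}\sum_{y,r}e^{-ip\cdot(y+r/2)}\chi(r)(n_{y+r,\downarrow}+n_{y\uparrow})c_{y\downarrow}c_{y+r,\uparrow},\\
\mathrm{III}&=L^2[T_k,K].
\end{aligned}$$

**Lemma 5.2.** *We have $\|\hat u_k^\#\|_+\lesssim1$ and $\|[\hat u_k,\mathcal H]\|_{\rm f}\lesssim L^{-1}$. Moreover,*
$$\|T_k\|\lesssim_\Omega L^{-1},\qquad\|T_k^\#\|_+\lesssim_\Omega L^{-1/2},\qquad\|[T_k,\hat u_j^\#]\|\lesssim_\Omega L^{-2}.$$

For the next two lemmas, let $\psi,\psi'$ be sequences indexed by $L$ with $\|\psi\|_+,\|\psi'\|_+\le1$. Define
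$$\theta_L(\xi)=\sum_ze^{-ip\cdot z}\langle d_z\psi',C_{z+\xi}\psi\rangle,\qquad\vartheta_L(r)=\theta_L(0,r,0,r).$$
Lemma 4.2 gives $|\theta_L(\xi)|\lesssim\langle x_1-x_2\rangle$. So along a subsequence, $\theta_L\to\theta$ and $\vartheta_L\to\vartheta$ pointwise.

Since $[\![\nabla d_z\psi']\!]\lesssim L^{-1/2}$, translating $\xi$ changes $\theta_L(\xi)$ by $O_\xi(L^{-1})$. Hence $\theta$ is a four-body function. In particular, $\vartheta$ is even and $\vartheta(0)=0$.

**Lemma 5.3.** $\langle\psi',(\mathrm{II}+\mathrm{III})\psi\rangle\to2Z^{-1}(\mathcal V-K_4\Omega,\theta)$.

**Lemma 5.4.** *We have $\theta=\vartheta(y_1-y_2)\theta_0+\zeta$ with $\|\zeta\|_2+\|\nabla\vartheta\|_2\lesssim1$. If $\bar\vartheta_L(R)$ denotes the mean of $\vartheta_L$ over $|r|_\infty\le R$, then for $0<\delta<1/8$*
$$\limsup_L|\vartheta_\infty-\bar\vartheta_L(\delta L)|\lesssim\delta^{1/2}.$$

These lemmas imply the main estimate of this section.

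**Proposition 5.5.** *Given $\bar n$, $k$ and $\varepsilon>0$, there are $\Omega$ and a polynomial $P_k$ such that*
$$\limsup_L\big\|L[\tilde u_k,\mathcal H]-\hat P_k\big\|_{\rm f}\le\varepsilon,$$
$$|P_k(u)-E'(u)_k|\le\varepsilon(1+\|\nabla u\|_2^2)\qquad\text{whenever }\|u\|_2^2\le\bar n .$$

*Proof.* Let $\sigma_\delta$ be the normalized indicator function of $[-\delta,\delta]^3$, and set
$$P_k(u)=4\pi^2\kappa|k|^2u_k+g\int e^{-2\pi ik\cdot x}|u_{\le M}|^2(\sigma_\delta*u)\,dx .$$
This is a polynomial. Hölder's inequality and $\|f\|_3^2\lesssim\|f\|_2\|f\|_{H^1}$ give
$$|P_k(u)-E'(u)_k|\lesssim(\delta^{1/2}+M^{-1/2})\|u\|_{H^1}^2 .$$

For the first claim it suffices to consider sequences $\psi,\psi'$ as above. By (11),
$$\|(\mathrm I-4\pi^2\kappa|k|^2\hat u_k)\psi\|\lesssim L^{-1}.$$
Apply Lemma 5.1 with accuracy $\varepsilon'$. Then Lemmas 5.3 and 5.4 give
$$\langle\psi',(\mathrm{II}+\mathrm{III})\psi\rangle=2Z^{-1}J_*\bar\vartheta_L(\delta L)+O(\varepsilon'+\delta^{1/2})+o(1).$$

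Let $\bar d_z$ be the mean of $d_{z+r}$ over $|r|_\infty\le\delta L$. Then
$$\bar\vartheta_L(\delta L)=\sum_ze^{-ip\cdot z}\langle d_z\psi',\bar d_zd_z\psi\rangle,$$
and $\|\bar d_z\|\lesssim_\delta L^{-1}$ by (5). In the expansion $d_z=L^{-1}\sum_je^{2\pi ij\cdot z/L}\hat v_j$, keep only the modes $|j|\le M$ in $d_z\psi$ and $d_z\psi'$. By Lemma 4.3(b), the error is $O_\delta(M^{-1})$.

After summing over $z$, only finitely many modes of $\bar d_z$ remain. By Lemmas 4.3(b) and 5.2, we may replace each $\hat v_j$ by $Z^{-1}\hat u_j$. Since $2J_*Z^{-4}=g$, we obtain the cubic part of $\hat P_k$.

It remains to choose $\varepsilon'$ and $\delta$ small, and then $M$ large. ∎

### Proofs of the Lemmas

*Proof of Lemma 5.1.* Periodize $\chi$ and $\Omega$, and let $\Psi$ be the four-fermion state on the torus with wave function $\theta_0-\Omega$. Then $L^{-3}\langle\Psi,K\Psi\rangle\to J(\Omega)$.

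The function $f(r)=(\theta_0-\Omega)(0,r,0,r)$ vanishes at $0$ and tends to $1$ at infinity. Furthermore, $\liminf L^{-3}\Gamma(\Psi)^2\ge\|\nabla f\|_2^2$. So Lemma 4.1 and (12) give $J(\Omega)\ge c>0$, uniformly in $\Omega$. Hence $J_*>0$.

Choose $\Omega$ with $J(\Omega)\le J_*+\tau^2$, where $0<\tau\le1$, and replace it by its best multiple. Then $(\Omega,K_4\Omega)=(\mathcal V,\Omega)$. Thus $F=\mathcal V-K_4\Omega$ satisfies $(F,\theta_0)=J(\Omega)$.

For every real, finitely supported four-body function $\eta$ and every real $s$, we have $J(\Omega+s\eta)\ge J(\Omega)-\tau^2$. This implies
$$|(F,\eta)|^2\le\tau^2(\eta,K_4\eta). \tag{13}$$
As $K_4$ is bounded, (13) extends to $\eta\in\ell^2$. In particular, $|(F,\zeta)|\lesssim\tau\|\zeta\|_2$.

Now let $f=f(y_1-y_2)$ be real, even and finitely supported. Summing over neighbouring configurations modulo translations, we have
$$(f\theta_0,K_4f\theta_0)=(f^2\theta_0,\mathcal V)+\tfrac18\sum_{\xi\sim\xi'}(f(\xi)-f(\xi'))^2\theta_0(\xi)\theta_0(\xi')\lesssim\|\nabla f\|_2^2 .$$
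Here we used (12) and $\sum_{x_1,x_2}\theta_0^2\lesssim1$.

So (13) gives $|(F,f\theta_0)|\lesssim\tau\|\nabla f\|_2$. Since $F$ decays exponentially, this extends to the real and imaginary parts of $\vartheta-\vartheta_\infty$. Finally, $|\vartheta_\infty|\lesssim\|\nabla\vartheta\|_2$ because $\vartheta(0)=0$. The lemma follows by taking $\tau$ small in
$$(F,\theta)=\vartheta_\infty J(\Omega)+(F,(\vartheta-\vartheta_\infty)\theta_0)+(F,\zeta).\qquad∎$$

*Proof of Lemma 5.2.* Consider a sum over all translates of a normal-ordered monomial, with bounded coefficients. If the monomial contains both a creation and an annihilation operator, the sum has norm $O(L)$. If it contains at least an annihilation operator, the norm is $O(L^{3/2}L^{1/2})=O(L^2)$. Both bounds follow from the Cauchy–Schwarz inequality.

The first bound applies to $\mathrm{II}$, $\mathrm{III}$ and $L^2T_k$. The second applies to $L^4[T_k,\hat u_j^\#]$, in which every monomial keeps an annihilation operator. Also $\|\mathrm I\|\lesssim1$ by (5).

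Thus $\|[\hat u_k,\mathcal H]\|\lesssim1$ and $\|[T_k,\mathcal H]\|\lesssim_\Omega1$. Now (4) gives the bounds in $\|\cdot\|_+$.

Each term of $\mathrm{II}$ has one creation and three annihilation operators. So $\|\mathrm{II}\|_{\rm f}\lesssim L^{1/2}L^{-1/2}$ by Lemma 4.2. ∎

*Proof of Lemma 5.3.* Taking the adjoint of (7) gives
$$n_{w\downarrow}=Q_{w\downarrow}^*c_{w\downarrow}+\sum_z\chi(w-z)d_z^*c_{w\downarrow}c_{z\uparrow},\qquad n_{w\uparrow}=Q_{w\uparrow}^*c_{w\uparrow}+\sum_z\chi(w-z)d_z^*c_{z\downarrow}c_{w\uparrow}.$$
Insert these identities in $\mathrm{II}$. In the terms with $Q^*$, the operator $Q$ acts on $\psi'$ and three annihilation operators act on $\psi$. These terms are $O(L^{-1})$ by Lemma 4.2.

In the remaining terms we replace the phase by $e^{-ip\cdot z}$, at cost $O(L^{-1})$. By dominated convergence and (2), they converge to $2Z^{-1}(\mathcal V,\theta)$.

For $\mathrm{III}$ we use $[d_z^*C,K]=d_z^*[C,K]+[d_z^*,K]C$. The second summand contributes $O_\Omega(L^{-1})$ by Lemma 4.2. As in (6),
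$$[C_\xi,K]=(K_4C)_\xi-U\sum_j(n_{x_j\downarrow}+n_{y_j\uparrow})C_\xi .$$
A term with a factor $n_{z+w,\sigma}$ is bounded by
$$[\![c_{z+w,\sigma}d_z\psi']\!]\,[\![C_{z+\xi}\psi]\!]\lesssim\langle w\rangle\langle y_1-y_2\rangle L^{-1}. \tag{14}$$
The remaining term converges to $-2Z^{-1}(K_4\Omega,\theta)$. ∎

*Proof of Lemma 5.4.* **Step 1: the bound on $\zeta$.** Define a bounded operator on $\ell^2(\mathbb Z^{12}/\mathbb Z^3)$ by
$$(\Pi_1\theta)(\xi)=\sum_{j=1,2}\chi(x_1-y_j)\theta(y_j,x_2,y_1,y_2).$$
Define $\Pi_2$ in the same way in the variable $x_2$. By antisymmetry, $\Pi_1\Pi_2\theta=\vartheta(y_1-y_2)\theta_0$. Therefore
$$\zeta=(1-\Pi_1)\theta+\Pi_1(1-\Pi_2)\theta,$$
and by symmetry it suffices to bound $(1-\Pi_1)\theta$.

Move $c_{x_1\uparrow}$ to the right end of $C_\xi$ and insert (7). We have
$$c_{y_1\downarrow}c_{y_2\downarrow}n_{w\downarrow}=(\delta_{wy_1}+\delta_{wy_2}+n_{w\downarrow})c_{y_1\downarrow}c_{y_2\downarrow},$$
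and so
$$(1-\Pi_1)C_\xi=\pm c_{y_1\downarrow}c_{y_2\downarrow}c_{x_2\uparrow}Q_{x_1\uparrow}+\sum_w\chi(x_1-w)n_{w\downarrow}C_{(w,x_2,y_1,y_2)} .$$
By (14), the last sum does not contribute in the limit.

Fix $x_1=0$ and test with a finitely supported $G(x_2,y_1,y_2)$. Put $Y_z=\sum G\,c_{z+y_1,\downarrow}c_{z+y_2,\downarrow}c_{z+x_2,\uparrow}$. Then
$$\Big|\sum G\,(1-\Pi_1)\theta\Big|\le\limsup_L\,[\![Y_z^*d_z\psi']\!]\,[\![Q_{z\uparrow}\psi]\!].$$
In normal order, $Y_zY_z^*$ is a constant of size at most $2\|G\|_2^2$, plus monomials that contain both creation and annihilation operators. Lemma 4.2 therefore gives
$$[\![Y_z^*d_z\psi']\!]^2\lesssim\|G\|_2^2L+O_G(L^{-1}).$$
Hence $\|(1-\Pi_1)\theta\|_2\lesssim1$.

**Step 2: the gradient of $\vartheta_L$.** We have $\vartheta_L(r)=\sum_ze^{-ip\cdot z}\langle D_z\psi',d_{z+r}\psi\rangle$. Let $G$ be supported in $|r|_\infty\le R\le L/8$. Then
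$$\Big|\sum_rG(r)\nabla_i\vartheta_L(r)\Big|\le\Gamma(\psi)\Big(\sum_x\Big\|\sum_z\overline{G(x-z)}e^{ip\cdot z}D_z\psi'\Big\|^2\Big)^{1/2}.$$
The operators $D_z$ are commuting projections. So the sum over $x$ is at most
$$\|G\|_2^2\Big(\bar nL\|\psi'\|^2+\sum_{|r|_\infty\le2R}B(r)^2\Big),$$
with $B$ evaluated in $\psi'$. By Lemma 4.2(b) and duality,
$$\sum_{|r|_\infty\le R}|\nabla\vartheta_L(r)|^2\lesssim1+R^2/L. \tag{15}$$
Letting $L\to\infty$ gives $\|\nabla\vartheta\|_2\lesssim1$.

**Step 3: the value at infinity.** For $R\le R'\le2R$, the Poincaré inequality and (15) give
$$|\bar\vartheta_L(R')-\bar\vartheta_L(R)|\lesssim R^{-1/2}+(R/L)^{1/2}.$$
Summing over dyadic scales, we obtain $|\bar\vartheta_L(\delta L)-\bar\vartheta_L(R)|\lesssim R^{-1/2}+\delta^{1/2}$. Now let $L\to\infty$, and then $R\to\infty$. ∎

## 6 The Energy Lemma

We call a sequence of possibly mixed states $\omega_L$ *admissible* if $\omega_L(\mathcal H)$ is bounded and the states are supported in $\mathcal N\le\bar nL$ for some $\bar n$. The preceding estimates extend to mixed states by spectral decomposition.

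**Lemma 6.1.** *Let $\omega_L$ be admissible. Along a subsequence there is a probability measure $\mu$ on $H^1(\mathbb T^3)$ with $\omega_L(\hat P)\to\int P\,d\mu$ for all polynomials $P$. For continuous $V$ it satisfies*
$$\int\|\nabla u\|_2^2\,d\mu\lesssim1+\liminf\omega_L(\mathcal H),\qquad \frac1L\sum_xV(x/L)\,\omega_L(n_{x\sigma})\to\iint V|u|^2\,dx\,d\mu .$$
*Moreover, $\|u\|_2^2\le\bar n$ almost surely. If the states have $\mathcal N=N$ with $N/L\to n$, then $\|u\|_2^2=n$ almost surely.*

We call $\mu$ the *limit measure*. The next lemma moves the low modes of a state and records the change of energy. For $f=f_{\le M}$ let
$$\Phi_su=u-(1-e^{-s})(u_{\le M}-f).$$

**Lemma 6.2.** *Let $\omega_L$ be admissible with limit measure $\mu$, and let $\omega_L(\mathcal H)\to e$. For all $s_0,\eta>0$ there is an admissible sequence $\omega_L'$ whose limit measure is the image of $\mu$ under $\Phi_{s_0}$, and*
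$$\limsup_L\Big|\omega'_L(\mathcal H)-e-\int\big(E(\Phi_{s_0}u)-E(u)\big)d\mu\Big|\le\eta .$$

The integrand here is bounded by a constant times $1+\|u\|_{H^1}^2$, because $\Phi_su-u$ is a bounded trigonometric polynomial.

**Lemma 6.3 (Energy Lemma).** *If $\omega_L$ is admissible with limit measure $\mu$, then*
$$\int E\,d\mu\le\liminf_L\omega_L(\mathcal H).$$

### Proofs of the Lemmas

*Proof of Lemma 6.1.* Choose a subsequence along which every $\omega_L(\hat P)$ converges. By Lemma 4.3(a), the limit is a positive functional on the commutative algebra of polynomials, and multiplication by each $u_k$ is bounded with respect to it. By the GNS construction and the spectral theorem, it is a probability measure on a countable product of discs.

The gradient bound follows from Lemma 4.3(b). For the density, use Lemma 4.3(c) and restrict $d_z$ to the modes $|j|\le M$. By Lemma 4.3(b), the error is $O(M^{-1})$. Then let $L\to\infty$ and $M\to\infty$.

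Now suppose $\int|P|^2d\mu>0$. By Lemma 5.2, the normalized states
$$\omega_L^P=\omega_L(\hat P^*\cdot\hat P)/\omega_L(\hat P^*\hat P)$$
are admissible. Their limit measure is proportional to $|P|^2\mu$, and $\hat P$ changes $\mathcal N$ only by $O(1)$. Applying the density formula with $V=1$ to all these states gives the two statements on $\|u\|_2^2$. ∎

*Proof of Lemma 6.2.* Let $\omega_L$ be supported in $\mathcal N\le n_0L$. We fix $\bar n>n_0$ below. Choose $\tilde u_k$ for $|k|\le M$ by Proposition 5.5, with accuracy $\varepsilon$.

On the space $\mathcal N\le\bar nL$, consider the auxiliary Lindblad evolution
$$\partial_s\rho=L\sum_{|k|\le M}\big(2\tilde u_k\rho\tilde u_k^*-\tilde u_k^*\tilde u_k\rho-\rho\tilde u_k^*\tilde u_k\big)+[G,\rho].$$
Here $G$ is the compression of $L\sum_k(f_k\tilde u_k^*-\bar f_k\tilde u_k)$ to this space. Let $\omega_{L,s}$ be the solution that starts at $\omega_L$.

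**Step 1: the cutoff is negligible.** The dissipative part does not increase the expectation of $e^{\mathcal N}$. The operator $G$ changes $\mathcal N$ by one and has norm at most $C_f\sqrt{\bar n}L$. Hence
$$\omega_{L,s}(e^{\mathcal N})\le\exp\big((n_0+C_f'\sqrt{\bar n}\,s)L\big).$$
Fix $\bar n>n_0+C'_f\sqrt{\bar n}\,s_0+1$, independently of $\varepsilon$. For $s\le s_0$, the top sector then has probability $O(e^{-L})$.

**Step 2: the limit measure.** Lemmas 4.3(a) and 5.2 give
$$L[\tilde u_k^*,\hat P]=-\widehat{\partial_{u_k}P}+o(1),\qquad L[\hat P,\tilde u_k]=-\widehat{\partial_{\bar u_k}P}+o(1)$$
in operator norm. Therefore $\partial_s\omega_{L,s}(\hat P)=\omega_{L,s}(\widehat{\mathcal AP})+o(1)$, where
$$\mathcal A=-\sum_{|k|\le M}\Big((u_k-f_k)\partial_{u_k}+\overline{(u_k-f_k)}\,\partial_{\bar u_k}\Big).$$
This operator generates $\Phi_s$, and each polynomial lies in a finite-dimensional $\mathcal A$-invariant space. It follows that $\omega_{L,s}(\hat P)\to\int P\circ\Phi_s\,d\mu$.

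**Step 3: the energy.** Since $\mathcal H$ commutes with the cutoff, we have exactly
$$\partial_s\omega_{L,s}(\mathcal H)=-2\,\mathrm{Re}\sum_{|k|\le M}\omega_{L,s}\big((\tilde u_k-f_k)^*L[\tilde u_k,\mathcal H]\big).$$
For fixed $\varepsilon$, the right-hand side is bounded by $C_\varepsilon\,\omega_{L,s}(1+\mathcal H)$. So the states remain admissible, and along a subsequence $\omega_{L,s}(\mathcal H)$ converges uniformly to a function $e(s)$.

By Lemma 5.2, $\limsup_L\|\tilde u_k\|_+$ is bounded independently of $\varepsilon$. Proposition 5.5 and Lemma 6.1 therefore give
$$\Big|e(s)-e-\int\big(E(\Phi_su)-E(u)\big)d\mu\Big|\le C\varepsilon\int_0^s(1+e(s'))\,ds',$$
with $C$ independent of $\varepsilon$. By Grönwall's lemma, the right-hand side is at most $\eta$ for small $\varepsilon$. Every subsequence has a further subsequence of this kind, so we may take $\omega_L'=\omega_{L,s_0}$. ∎

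*Proof of Lemma 6.3.* Pass to a subsequence with $\omega_L(\mathcal H)\to e$. Apply Lemma 6.2 with $f=0$, and use $\mathcal H\ge-o(1)$. Letting $\eta\to0$ and $s_0\to\infty$ gives
$$e\ge\int E_M\,d\mu,\qquad E_M(u)=E(u)-E(u-u_{\le M}). \tag{16}$$
We have $E_M\to E$ pointwise. To justify the limit $M\to\infty$, we localize (16).

Along a further subsequence, define $\nu(P)=\lim\omega_L((1+\mathcal H)\hat P)$. Lemmas 4.3(a) and 5.2, together with (4), show that
$$\nu(|P|^2)=\lim\omega_L(\hat P^*(1+\mathcal H)\hat P)\ge0,\qquad \nu(|u_k|^2|P|^2)\lesssim\nu(|P|^2).$$
As in Lemma 6.1, $\nu$ is therefore a finite measure on a product of discs.

Applying (16) to the states $\omega_L^P$ gives
$$\int|P|^2d\nu\ge\int|P|^2(1+E_M)\,d\mu .$$
By the Stone–Weierstrass theorem, $\nu\ge(1+E_M)\mu$ as measures. Thus the $\mu$-density of the absolutely continuous part of $\nu$ is at least $1+E_M$ almost everywhere, for every $M$. It is therefore at least $1+E$. Since $\nu(1)=1+e$, the lemma follows. ∎

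## 7 Proof of Theorem 1

We may assume that $E^{\psi_L}$ is bounded. By energy conservation, the states $\omega_{L,t}$ of $\psi_L(t)$ are then admissible, uniformly in $t$. It suffices to treat $t\ge0$, and to show that every subsequence has a further subsequence along which the bound holds.

**Lemma 7.1.** *Along a subsequence, $\omega_{L,t}$ has a limit measure $\mu_t$ for every $t$. For all polynomials $P$,*
$$\int P\,d\mu_t-\int P\,d\mu_0=\int_0^t\!\!\int dP(u)[-iE'(u)]\,d\mu_s\,ds .$$

Decompose $u=c\varphi_t+w$ with $w\perp\varphi_t$. Almost surely, $\|w\|_2^2=n(1-|c|^2)$. By (5), we can approximate $\varphi_t$ in $b(\varphi_t)$ by trigonometric polynomials, and so
$$\lim_L\alpha(\psi_L(t),\varphi_t)=\frac1n\int\|w\|_2^2\,d\mu_t. \tag{17}$$
The counting functional with the square-root weight is
$$\beta(t)=\int\|w\|_2\,d\mu_t .$$
Put $\Delta=\limsup|E^{\psi_L}-E(\varphi_0)|$.

**Lemma 7.2.** *With a constant $C$ depending only on $U$ and $\sup_{s\le t}\|\varphi_s\|_{H^2}$, we have*

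*(a) $\displaystyle\beta(t)\le\beta(0)+C\int_0^t\Big(\beta(s)+\int\|\nabla w\|_2^2\,d\mu_s\Big)ds$,*

*(b) $\displaystyle\kappa\int\|\nabla w\|_2^2\,d\mu_t\le\Delta+C\beta(t)$.*

*Proof of Theorem 1.* Lemma 7.2 and Grönwall's lemma give $\beta(t)\le C(t)(\beta(0)+\Delta)$. By (17),
$$\lim\alpha(\psi_L(t),\varphi_t)\le n^{-1/2}\beta(t),\qquad\beta(0)^2\le n\lim\alpha(\psi_L,\varphi_0).$$
This proves the theorem. ∎

### Proofs of the Lemmas

*Proof of Lemma 7.1.* Let $\tilde P$ be $\hat P$ with each $\hat u_k$ replaced by $\tilde u_k$. Then $\|\tilde P-\hat P\|=O_\Omega(L^{-1})$, and
$$\partial_t\omega_{L,t}(\tilde P)=-i\,\omega_{L,t}(L[\tilde P,\mathcal H]).$$
Expand the commutator by the Leibniz rule. In each term we use Proposition 5.5 for the commutator and Lemma 5.2 for the other factors.

The choice $\varepsilon=1$ gives
$$|\omega_{L,t}(\hat P)-\omega_{L,s}(\hat P)|\le C_P|t-s|+o(1).$$
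So a single subsequence works for all $t$. Along it, the asserted identity holds up to an error $C_P\varepsilon t$, for every $\varepsilon>0$. ∎

*Proof of Lemma 7.2.* (a) We have $|\langle f,E'(u)\rangle|\lesssim\|f\|_{H^2}(1+\|u\|_{H^1}^2)$. Hence, by Fourier truncation of $\varphi_t$ and polynomial approximation of the square root, Lemma 7.1 extends to the time-dependent test function
$$\big(n-|\langle\varphi_t,u\rangle|^2/n+\eta\big)^{1/2}=(\|w\|_2^2+\eta)^{1/2},\qquad\eta>0 .$$
Along the GP vector field, the derivative of $\langle\varphi_t,u\rangle$ is $-ig\langle\varphi_t,(|u|^2-|\varphi_t|^2)u\rangle$. The derivative of $\|w\|_2^2$ is therefore
$$-2g\,\mathrm{Im}\big(\bar c\,\langle\varphi_t,(|u|^2-|\varphi_t|^2)w\rangle\big).$$
Since
$$\big||u|^2-|\varphi_t|^2\big|\le n^{-1}\|w\|_2^2|\varphi_t|^2+2|\varphi_t||w|+|w|^2,$$
this derivative is bounded by
$$C(\|w\|_2^2+\|w\|_3^3)\le C\|w\|_2\,(\|w\|_2+\|\nabla w\|_2^2).$$
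Divide by $2(\|w\|_2^2+\eta)^{1/2}$, integrate, and let $\eta\to0$.

(b) The quartic part of $E$ is convex, and $1-|c|^2=\|w\|_2^2/n$. Hence
$$E(u)\ge E(c\varphi_t)+2\,\mathrm{Re}\langle E'(c\varphi_t),w\rangle+\kappa\|\nabla w\|_2^2\ge E(\varphi_t)+\kappa\|\nabla w\|_2^2-C\|w\|_2 .$$
Integrate with respect to $\mu_t$, and use the Energy Lemma and the conservation of both energies. ∎

## 8 Proof of Theorem 2

*Part (a).* Suppose first that $\varphi$ is a trigonometric polynomial. For $\lambda>0$ put
$$\hat n_\varphi=\frac{b(\varphi)^*b(\varphi)}{nL},\qquad W=\lambda(n-\hat n_\varphi).$$
Let $F(N')$ be the lowest eigenvalue of $\mathcal H+W$ in the sector $\mathcal N=N'$.

**Step 1: removing a pair.** We claim that for large $L$
$$F(N'-1)\le F(N')+C_\lambda/L\qquad\text{if }\ \tfrac n2\le\tfrac{N'}L\le2n\ \text{ and }\ F(N')\le E(\varphi)+2. \tag{18}$$
The corresponding eigenvector $\psi$ satisfies $\|\psi\|_+\lesssim_\lambda1$. By Lemma 4.3(b) and (c), there is a $k$ in a fixed finite set with $\|\hat u_k\psi\|\ge c_\lambda>0$. Lemmas 4.3(a) and 5.2 give
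$$\langle\hat u_k\psi,(\mathcal H+W-F(N'))\hat u_k\psi\rangle=-\langle\hat u_k\psi,[\hat u_k,\mathcal H+W]\psi\rangle\lesssim_\lambda L^{-1}.$$
This proves (18).

**Step 2: a state with slightly too many pairs.** Let $\rho>1$ be close to $1$. Apply Lemma 6.2 to the vacuum, with $s_0=1$ and $(1-e^{-1})f=\rho\varphi$. We obtain states $\omega_L$ with limit measure $\delta_{\rho\varphi}$ and energy at most $E(\rho\varphi)+\eta+o(1)$.

In these states, $\hat n_\varphi$ converges in probability to $\rho^2n$. The operator $\mathcal N/L-\hat n_\varphi$ is at least $-o(1)$ by (5), and its mean tends to zero by Lemma 6.1. Hence $\mathcal N/L\to\rho^2n$ in probability.

The operator $\mathcal H+W$ is bounded below and commutes with $\mathcal N$, and $\lim\omega_L(W)<0$. So there are sectors $N'$ with
$$N'/L\to\rho^2n,\qquad F(N')\le E(\rho\varphi)+\eta+o(1).$$

**Step 3: conclusion.** Iterate (18) from $N'$ down to $N$. Its hypothesis stays valid if $\eta$ and $\rho-1$ are small. Letting $\eta\to0$ and $\rho\to1$ gives $\limsup F(N)\le E(\varphi)$.

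For the eigenvectors $\psi_L$ belonging to $F(N)$, this means
$$E^{\psi_L}+\lambda n\,\alpha(\psi_L,\varphi)\le E(\varphi)+o(1).$$
Both terms on the left are at least $-o(1)$. A diagonal sequence with $\lambda\to\infty$ therefore has $\alpha\to0$ and $\limsup E^{\psi_L}\le E(\varphi)$.

For general $\varphi\in H^2$, approximate it in $H^2$ by trigonometric polynomials of mass $n$, use (5), and take another diagonal sequence.

Since $\alpha\to0$, every limit measure is supported on $\{e^{i\tau}\varphi:\tau\in\mathbb R\}$. The Energy Lemma then gives $\liminf E^{\psi_L}\ge E(\varphi)$.

*Part (b).* Because $g>0$, the functional $E+2\int V|\cdot|^2$ has a minimizer $\varphi$ of mass $n$, and it is unique up to a phase [LSY]. Elliptic regularity gives $\varphi\in H^2$. The states of part (a), together with Lemma 6.1, give the upper bound on $L(\mathsf E_L+2mN)$.

It follows that the ground states are admissible. If $\mu$ is one of their limit measures, Lemmas 6.1 and 6.3 give along the corresponding subsequence
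$$\liminf L(\mathsf E_L+2mN)\ge\int\Big(E(u)+2\int V|u|^2\Big)d\mu,$$
and $\|u\|_2^2=n$ almost surely.

Hence the energies converge to the minimum, and $\mu$ is supported on $\{e^{i\tau}\varphi\}$. This implies $\alpha(\psi_L,\varphi)\to0$. Subtracting the potential energy gives $E^{\psi_L}\to E(\varphi)$. ∎
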